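\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\wrt}{\,\mathrm{d}}
\newcommand{\wt}{\operatorname{wt}}

\title[Wiener's lemma on discrete groups]{The discrete groups \\ for which Wiener's lemma holds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a discrete group.
We show that the convolution algebra $\ell^1(G)$ is hermitian, that is, its self-adjoint elements have real spectra, if and only if $G$ has no ICC quotient.
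This condition is also equivalent to Wiener's lemma for $G$ and to the rigid symmetry of $G$.
In particular, a finitely generated group is hermitian if and only if it is virtually nilpotent.
We also show that all finitely supported self-adjoint elements have real spectra if and only if all finitely generated subgroups of $G$ have subexponential growth.
In both results, the spectrum may be taken on $\ell^p(G)$ for any $p$ other than $2$.

The positive results use submultiplicative norms that are of Hilbert space type along the cosets of a normal subgroup and of $\ell^1$ type across them.
Crude comparisons between these norms become exact when they are applied to convolution powers.
The negative results come from averaging the norms of convolution powers over a torus.
\end{abstract}

\maketitle

\section{Introduction}

Unless it is said to be locally compact, a \emph{group} in this paper is a discrete group, of any cardinality.
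We determine the groups to which Wiener's lemma on the inversion of absolutely convergent Fourier series extends.

The statements require a little terminology, on which Section 2 expands.
The space $\ell^1(G)$ is a Banach star-algebra under convolution, with $f^*(x) = \overline{f(x^{-1})}$.
Each $f$ in $\ell^1(G)$ acts on $\ell^p(G)$ by left convolution, and $\sigma_p(f)$ denotes the spectrum of this operator.
If $h = h^*$, then $\sigma_2(h)$ is real, but $\sigma_1(h)$, which is also the spectrum of $h$ in the algebra $\ell^1(G)$, need not be.

A Banach star-algebra is \emph{hermitian} (or \emph{symmetric}) if all its self-adjoint elements have real spectra.
A group $G$ is called \emph{hermitian} if $\ell^1(G)$ is hermitian, and \emph{rigidly symmetric} if the convolution algebra $\ell^1(G;A)$ of $A$-valued functions is hermitian for every $C^*$-algebra $A$.
It is called \emph{quasi-hermitian} if $\sigma_1(h)$ is real for all finitely supported self-adjoint $h$.
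An \emph{ICC group} is a nontrivial group in which every conjugacy class other than $\{e\}$ is infinite.

\begin{theoremA}
For a group $G$, the following are equivalent:
\begin{enumerate}[\upshape(a)]
\item $G$ is hermitian;
\item for some $p \in [1,\infty] \setminus \{2\}$, the set $\sigma_p(h)$ is real for all self-adjoint $h \in \ell^1(G)$;
\item every $f \in \ell^1(G)$ that is invertible on $\ell^2(G)$ is invertible in $\ell^1(G)$;
\item $G$ is rigidly symmetric;
\item no quotient of $G$ is an ICC group.
\end{enumerate}
If $G$ is finitely generated, then these conditions hold if and only if $G$ is virtually nilpotent.
\end{theoremA}

For finitely supported functions, the dividing line lies elsewhere.

\begin{theoremB}
For a group $G$, the following are equivalent:
\begin{enumerate}[\upshape(a)]
\item $G$ is quasi-hermitian;
\item for some $p \in [1,\infty] \setminus \{2\}$, the set $\sigma_p(h)$ is real for all finitely supported self-adjoint $h$;
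\item every finitely supported $f$ that is invertible on $\ell^2(G)$ is invertible in $\ell^1(G)$;
\item every finitely generated subgroup of $G$ has subexponential growth.
\end{enumerate}
\end{theoremB}

In Theorem B, the sufficiency of (d) goes back to Hulanicki \cite{Hu66, Hu72}; its necessity is what is new.
The two theorems answer the following questions, which to our knowledge were open.
\begin{enumerate}[(i)]
\item Is there a finitely generated hermitian group whose growth is not polynomial? There is not.
\item Is every hermitian discrete group rigidly symmetric? It is.
\item Is there a finitely generated quasi-hermitian group of exponential growth? There is not.
\end{enumerate}
The strongest general restriction that we know of in the literature is the theorem of Samei and Wiersma \cite{SW20} that quasi-hermitian groups are amenable.

Our starting point is the method by which Cowling \cite{Co23}, building on \cite{CHH88} and \cite{SW24}, estimates matrix coefficients of semisimple Lie groups.
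It is described at the end of Section 2.
In Section 4, we also use it to classify the hermitian locally compact groups that have a compact conjugation-invariant neighbourhood of the identity.

\section{Notation and Background}

This section collects the facts that we use and describes earlier work.
The first three lemmas are known in essence, but their proofs are short and we include them.

\subsection*{Convolution operators and their spectra}

We write $f^k$ for the $k$th convolution power of $f$, and $r(f)$ for the spectral radius of an element $f$ of a Banach algebra.
Left convolution by $f$ on $\ell^p(G)$ is denoted by $\lambda_p(f)$, and its spectral radius by $r_p(f)$.
We abbreviate $\lambda_2$ to $\lambda$.
Clearly $\norm{f^k}_p \leq \norm{\lambda_p(f)^k}$.

If $\lambda_1(f)$ is invertible, then its inverse commutes with right translations, and so is convolution by an element of $\ell^1(G)$.
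Hence $\sigma_1(f)$ is the spectrum of $f$ in $\ell^1(G)$, and $\sigma_p(f) \subseteq \sigma_1(f)$ for all $p$.
If $h = h^*$ and $1 \leq p < 2$, then by duality $\sigma_{p'}(h)$ is the complex conjugate of $\sigma_p(h)$, where $p'$ is the conjugate index.
Therefore in condition (b) of both theorems we may suppose that $p < 2$.

\begin{lemma}[Hulanicki \cite{Hu72}]\label{lem:Hul}
Let $\pi$ be a star-representation of a Banach star-algebra $\mathcal{A}$ on a Hilbert space, and let $\mathcal{A}_0$ be a star-subalgebra such that $r(f) \leq \norm{\pi(f)}$ for all $f \in \mathcal{A}_0$.
\begin{enumerate}[\upshape(a)]
\item Every self-adjoint element of $\mathcal{A}_0$ has real spectrum in $\mathcal{A}$.
\item Suppose that $\mathcal{A}$ is unital, $1 \in \mathcal{A}_0$ and $\pi(1) = 1$. If $f \in \mathcal{A}_0$ and $\pi(f)$ is invertible, then $f$ is invertible in $\mathcal{A}$.
\end{enumerate}
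\end{lemma}

\begin{proof}
Suppose that $h = h^* \in \mathcal{A}_0$ has a nonreal spectral value $t$.
By Runge's theorem, there is a polynomial $P$ such that $|tP(t)|$ exceeds the maximum of $|xP(x)|$ over the spectrum of $\pi(h)$.
Then $r(hP(h)) > \norm{\pi(hP(h))}$, a contradiction.

If $\pi(f)$ is invertible, then $r(1 - \epsilon f^* f) \leq \norm{1 - \epsilon\pi(f)^*\pi(f)} < 1$ for small positive $\epsilon$, so $f^*f$ is invertible.
The same holds for $ff^*$, and hence for $f$.
\end{proof}

\begin{lemma}\label{lem:Dini}
Let $z \mapsto T_z$ be a continuous map from a compact space into a Banach algebra.
Then
\[
\limsup_{k \to \infty} \, \sup_z \norm{T_z^k}^{1/k} \leq \sup_z r(T_z).
\]
\end{lemma}

\begin{proof}
Take $s > \sup_z r(T_z)$.
The open sets $\{ z : \norm{T_z^{2^j}} < s^{2^j} \}$ increase with $j$ and cover the space, so one of them is the whole space.
For this $j$, division of $k$ by $2^j$ shows that $\norm{T_z^k} \leq C s^k$ for all $k$ and $z$.
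\end{proof}

The next lemma is a form of the spectral interpolation argument of Samei and Wiersma \cite{SW20}.

\begin{lemma}\label{lem:interp}
Suppose that $1 \leq p < q < 2$ and $h = h^* \in \ell^1(G)$.
If $\sigma_p(h)$ is real, then $\sigma_q(h) \subseteq \sigma_2(h)$.
\end{lemma}

\begin{proof}
Define $s \in (0,1)$ by $1/q = (1-s)/p + s/2$, and let $P$ be a polynomial.
The Riesz--Thorin theorem, applied to the powers of $P(h)$, and the spectral mapping theorem show that
\[
\max_{\sigma_q(h)} |P| \leq \Bigl( \max_{\sigma_p(h)} |P| \Bigr)^{1-s} \Bigl( \max_{\sigma_2(h)} |P| \Bigr)^{s} .
\]
Let $I$ be a compact real interval that contains $\sigma_p(h)$ and $\sigma_2(h)$, and take $t \in \C \setminus \sigma_2(h)$ and $\epsilon > 0$.
We may choose $P$ such that $|P(t)| \geq 1$, $|P| \leq 2$ on $I$, and $|P| \leq \epsilon$ on $\sigma_2(h)$.
This follows from Weierstrass' theorem if $t \in I$, and from Runge's theorem otherwise.
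If $t$ were in $\sigma_q(h)$, then we would have $1 \leq 2^{1-s}\epsilon^s$, which is false for small $\epsilon$.
\end{proof}

\subsection*{Conjugacy classes and growth}

The groups without ICC quotients are also known as the FC-hypercentral groups.
A finitely generated group has no ICC quotient if and only if it is virtually nilpotent \cite{DM56, Mc56}, and by Gromov's theorem \cite{Gr81}, this happens if and only if it has polynomial growth.
We also need B.~H. Neumann's theorem \cite{Ne54} that a group is never the union of finitely many cosets of subgroups of infinite index.

Let $S$ be a nonempty finite subset of a group.
By submultiplicativity, $|S^k|^{1/k}$ converges to its infimum.
Condition (d) of Theorem B states that the limit is $1$ for every $S$.

The following lemma is proved by the reordering argument used for Dicman's lemma.

\begin{lemma}\label{lem:Dicman}
If $T$ is a finite conjugation-invariant subset of a group, then $|T^m| \leq (m+1)^{|T|}$ for all $m \geq 1$.
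\end{lemma}

\begin{proof}
Order $T$, and write each element of $T^m$ as a product of $m$ elements of $T$ in the lexicographically least way.
Since $tt' = t'(t'^{-1}tt')$, no factor $t$ is followed by a smaller factor $t'$.
So the expression is determined by the number of times that each element of $T$ occurs in it.
\end{proof}

\subsection*{Two inequalities on tori}

We write $\T$ for the unit circle, and integrate over tori with respect to Haar probability measure.
If $P$ is a nonzero polynomial in $d$ variables with integer coefficients, then
\begin{equation}\label{eq:Mahler}
\int_{\T^d} \log |P(z)| \wrt z \geq 0 .
\end{equation}
This is the basic property of Mahler measure \cite{Ma62}.
Indeed, by Jensen's formula, the integral does not increase when $P$ is replaced by its leading coefficient in one of the variables, and we may use induction on $d$.

Next, identify $\T^{n \times n}$ with the set of $n \times n$ matrices whose entries have modulus $1$.
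There is an absolute constant $C_0$ such that the operator norm satisfies
\begin{equation}\label{eq:random}
\int_{\T^{n \times n}} \norm{Z} \wrt Z \leq C_0 \sqrt{n} .
\end{equation}
This is the standard bound for matrices with independent, bounded entries of mean zero \cite[Section 4.4]{Ve18}, applied to the real and imaginary parts of $Z$.

\subsection*{History of hermitian groups}

Abelian groups are hermitian by Gelfand theory, and groups with finite conjugacy classes are hermitian too; see \cite{Pa78}.
Hulanicki \cite{Hu70} proved that nilpotent groups are hermitian.
Ludwig \cite{Lu79} extended this to compact extensions of locally compact nilpotent groups, and Losert \cite{Lo01} to compactly generated groups of polynomial growth.
Leptin and Poguntke \cite{LP79} showed that discrete nilpotent groups are rigidly symmetric.
The stronger property is the one needed in applications to matrix algebras, and it has not been known whether it follows from the weaker one; see \cite{Po92, FGL08}.
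Barnes \cite{Ba90} related hermitian groups to the independence of $\sigma_p(f)$ from $p$.
The surveys \cite{Pa78} and \cite{Gr10} contain more.

In the other direction, Jenkins \cite{Je70} showed that a group with a free subsemigroup on two generators is not quasi-hermitian.
Fountain, Ramsay and Williamson \cite{FRW76} found a locally finite group that is not hermitian, so subexponential growth does not suffice.
Palma \cite{Pa15} showed that groups whose growth rate is large enough, relative to the size of a generating set, are not hermitian.
Samei and Wiersma \cite{SW20} proved that quasi-hermitian locally compact groups are amenable, and noted that Jenkins' theorem settles question (iii) for elementary amenable groups.
These results give no general information about groups of intermediate growth, or about amenable torsion groups of exponential growth.

We now recall the method of \cite{Co23}.
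There a function on a semisimple Lie group is measured by taking an $L^2$ norm over each double coset of a maximal compact subgroup, and then a weighted $L^1$ norm over the set of double cosets.
The resulting norm is submultiplicative.
Consequently an inequality that involves this norm and an unknown constant may be applied to convolution powers, and the constant disappears when roots are taken.

We use norms of the same mixed kind, with the cosets of a normal subgroup in place of the double cosets.
The factor that disappears is now a polynomial in the exponent, and the argument may be repeated along a chain of normal subgroups.
For an abelian group, it reduces to an elementary proof of Wiener's lemma in the spirit of Cohen \cite{Co61}.
For the negative results we use the same principle in reverse: a lower bound for the average of $\norm{f_z^k}$ over a compact group of parameters $z$ yields a lower bound for the spectral radius of a single $f_z$.

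\section{Proofs}

We begin with a criterion that serves for the negative parts of both theorems.

\subsection*{A test for nonreal spectrum}

\begin{proposition}\label{prop:test}
Suppose that $1 \leq p < q < 2$, that $f \in \ell^1(G)$, and that
\begin{equation}\label{eq:test}
r_q(f) > 2 \norm{\lambda(f)} .
\end{equation}
Then for some $z \in \T$, the set $\sigma_p(zf + \bar z f^*)$ is not real.
\end{proposition}

\begin{proof}
Write $h_z = zf + \bar z f^*$.
Then $f^k = \int_{\T} z^{-k} h_z^k \wrt z$, so $\norm{\lambda_q(f)^k} \leq \sup_z \norm{\lambda_q(h_z)^k}$.
By Lemma \ref{lem:Dini}, $\sup_z r_q(h_z) \geq r_q(f)$.
Hence there exists $z$ for which
\[
r_q(h_z) > 2\norm{\lambda(f)} \geq \norm{\lambda(h_z)} .
\]
For this $z$, the set $\sigma_q(h_z)$ is not contained in $\sigma_2(h_z)$, and Lemma \ref{lem:interp} applies.
\end{proof}

\subsection*{Construction of the intermediate norms}

With Section 4 in mind, in this subsection we let $G$ be a unimodular locally compact group.
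Let $A$ be a $C^*$-algebra of operators on a Hilbert space $\cH$.
The convolution algebra $L^1(G;A)$ has the involution $f^*(x) = f(x^{-1})^*$ and the star-representation
\[
\lambda(f) = \int_G f(x) \otimes \lambda(x) \wrt x
\]
on $\cH \otimes L^2(G)$, where $\lambda(x)$ is left translation by $x$.

Let $N$ be an open normal subgroup of $G$.
For $c \in G/N$, write $f_c$ for the function that agrees with $f$ on the coset $c$ and vanishes elsewhere.
We define
\[
\norm{f}_{(N)} = \sum_{c \in G/N} \norm{\lambda(f_c)}
\qquad\text{and}\qquad
\rho_N(f) = \inf_{k \geq 1} \norm{f^k}_{(N)}^{1/k} .
\]
Thus $\norm{f}_{(G)} = \norm{\lambda(f)}$, and when $G$ is discrete, $\norm{f}_{(\{e\})} = \norm{f}_1$.

\begin{lemma}\label{lem:norms}
Let $N$ and $M$ be open normal subgroups of $G$, and take $f, g \in L^1(G;A)$.
\begin{enumerate}[\upshape(a)]
\item $\norm{f*g}_{(N)} \leq \norm{f}_{(N)} \norm{g}_{(N)}$. Hence $\rho_N(f) = \lim_k \norm{f^k}_{(N)}^{1/k}$ and $\rho_N(f^m) = \rho_N(f)^m$.
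\item If $N \subseteq M$, then $\norm{f}_{(M)} \leq \norm{f}_{(N)} \leq \norm{f}_1$.
\item If $f$ vanishes off $m$ cosets of $N$, then $\norm{f}_{(N)} \leq m \norm{\lambda(f)}$.
\item If $N$ is the union of a chain of open normal subgroups $N_i$, then $\rho_N(f) = \inf_i \rho_{N_i}(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $(f*g)_c = \sum_{d \in G/N} f_d * g_{d^{-1}c}$, and part (b) is the triangle inequality.

For (c), let $P_d$ be the projection of $\cH \otimes L^2(G)$ onto the functions that vanish off the coset $d$.
Then $\lambda(f_c) P_d = P_{cd} \lambda(f) P_d$.
As $d$ varies, these operators have mutually orthogonal initial spaces and mutually orthogonal ranges.
Therefore $\norm{\lambda(f_c)} \leq \norm{\lambda(f)}$ for every $c$.

For (d), suppose first that $f$ has compact support.
The support meets only finitely many cosets of any given $N_i$, so for large $i$, the cosets of $N_i$ and those of $N$ partition it in the same way.
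Hence $\norm{f}_{(N)} = \inf_i \norm{f}_{(N_i)}$.
By (b) and density, this equality holds for all $f$.
Apply it to $f^k$ and interchange the infima over $i$ and $k$.
\end{proof}

The next lemma is where an uncontrolled factor is removed by taking roots.

\begin{lemma}\label{lem:step}
Suppose that $N \subseteq M$ are open normal subgroups of $G$, and that $M/N$ is generated by a finite conjugacy class of $G/N$.
Then $\rho_N = \rho_M$.
\end{lemma}

\begin{proof}
Let $T$ consist of the identity of $G/N$, the elements of the conjugacy class and their inverses.
Then $T$ is finite and conjugation-invariant in $G/N$, and $M/N$ is the increasing union of the sets $T^m$.

Take $f \in L^1(G;A)$ and $\epsilon > 0$, and write $f = g + h$, where $g$ has compact support and $\norm{h}_1 < \epsilon$.
By the \emph{pieces} of $f$ we mean the functions $g_c$, where $c \in G/M$, together with the functions $h_d$, where $d \in G/N$.
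The series of all pieces $b$ converges absolutely to $f$ in $L^1(G;A)$, and
\[
\sum_b \norm{\lambda(b)} = \norm{g}_{(M)} + \norm{h}_{(N)} \leq \norm{f}_{(M)} + 2\epsilon .
\]

Only finitely many $g_c$ are nonzero, and each of them is carried by a finite subset of one coset of $M/N$ in $G/N$.
Each $h_d$ is carried by a single point of $G/N$.
So there is a positive integer $R$ such that every piece is carried by a set of the form $yT^R$, where $y \in G/N$.
Since $T$ is conjugation-invariant,
\[
y_1 T^R \, y_2 T^R \cdots y_k T^R = y_1 y_2 \cdots y_k \, T^{Rk} .
\]
By Lemmas \ref{lem:Dicman} and \ref{lem:norms}(c), any $k$ pieces $b_1, \dots, b_k$ satisfy
\[
\norm{b_1 * \dots * b_k}_{(N)} \leq (Rk+1)^{|T|} \, \norm{\lambda(b_1)} \cdots \norm{\lambda(b_k)} .
\]
Summing over all $k$-tuples of pieces, we obtain
\[
\norm{f^k}_{(N)} \leq (Rk+1)^{|T|} \bigl( \norm{f}_{(M)} + 2\epsilon \bigr)^k .
\]

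We take $k$th roots and let $k \to \infty$, which eliminates $R$, and then let $\epsilon \to 0$.
This shows that $\rho_N(f) \leq \norm{f}_{(M)}$ for all $f$.
Replacing $f$ by its powers gives $\rho_N(f) \leq \rho_M(f)$.
The opposite inequality follows from Lemma \ref{lem:norms}(b).
\end{proof}

\begin{proposition}\label{prop:positive}
Suppose that $N_0$ is an open normal subgroup of $G$ and that $G/N_0$ has no ICC quotient.
Then
\[
\rho_{N_0}(f) \leq \norm{\lambda(f)}
\qquad\forall f \in L^1(G;A).
\]
\end{proposition}

\begin{proof}
Consider the normal subgroups $N$ that contain $N_0$ and satisfy $\rho_N = \rho_{N_0}$.
By Lemma \ref{lem:norms}(d) and Zorn's lemma, there is a maximal such $N$.
If $N \neq G$, then $G/N$ has a finite conjugacy class other than $\{e\}$, and Lemma \ref{lem:step} contradicts maximality.
So $N = G$, and $\rho_{N_0}(f) = \rho_G(f) \leq \norm{\lambda(f)}$.
\end{proof}

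\subsection*{Groups with an ICC quotient}

From now until Section 4, $G$ is discrete again.
In this subsection, we suppose that there is a homomorphism $x \mapsto \bar x$ from $G$ onto an ICC group $Q$.
Note that $Q$ is infinite.

The plan is to take a function whose $\ell^q$ norm is much larger than its operator norm on $\ell^2(G)$, and to put separating elements between copies of it so that they cannot interact.
The function comes from the Rudin--Shapiro construction \cite{Ru59}.

\begin{lemma}\label{lem:RS}
For every $n \geq 0$, there are a set $E \subseteq G$ with $2^n$ elements, which maps injectively into $Q$, and a function $u$, equal to $\pm 1$ on $E$ and to $0$ elsewhere, such that $\norm{\lambda(u)} \leq 2^{(n+1)/2}$.
\end{lemma}

\begin{proof}
Put $E_0 = \{e\}$ and $u_0 = v_0 = \delta_e$.
Given $E_n$, $u_n$ and $v_n$, choose $x \in G$ such that $\bar x \bar E_n$ and $\bar E_n$ are disjoint, and put
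\[
E_{n+1} = E_n \cup xE_n, \qquad
u_{n+1} = u_n + \delta_x * v_n, \qquad
v_{n+1} = u_n - \delta_x * v_n .
\]
By induction, $u_n$ and $v_n$ are equal to $\pm1$ on $E_n$ and vanish elsewhere, and $u_n^* * u_n + v_n^* * v_n = 2^{n+1}\delta_e$.
Take $E = E_n$ and $u = u_n$.
\end{proof}

The separators are the switching elements that Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV19} used to construct bounded harmonic functions.
Recursive decoding of products by means of such elements appears there and in \cite{EK23}.

\begin{lemma}\label{lem:switch}
For every finite subset $B$ of $Q$, there exists $t \in Q$ such that
\begin{enumerate}[\upshape(a)]
\item $BtB$ and $B$ are disjoint;
\item if $x, y, x', y' \in B$ and $xty = x'ty'$, then $x = x'$ and $y = y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (a) excludes finitely many elements $t$, that is, finitely many cosets of the trivial subgroup.
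If (b) fails, then $t^{-1}(x'^{-1}x)t = y'y^{-1}$ for some $x, y, x', y' \in B$ with $x \neq x'$.
For each such quadruple, the set of solutions $t$ is empty or is a coset of the centraliser of $x'^{-1}x$, which has infinite index.
By Neumann's theorem, these cosets do not cover $Q$.
\end{proof}

Fix $E$ as in Lemma \ref{lem:RS}, and introduce symbols $\tau_1, \tau_2, \dots$.
A \emph{word} is a string
\[
w = a_0 \, \tau_{i_1} \, a_1 \, \tau_{i_2} \cdots \tau_{i_k} \, a_k ,
\]
where $k \geq 0$ and $a_0, \dots, a_k \in E$.
Its \emph{weight} is $\wt(w) = 4^{i_1} + \dots + 4^{i_k}$.
We are going to choose elements $t_1, t_2, \dots$ of $G$.
Once those that are needed have been chosen, we write $[w]$ for the element $a_0 t_{i_1} a_1 \cdots t_{i_k} a_k$ of $G$, and $\langle w \rangle$ for its image in $Q$.

Suppose that $t_1, \dots, t_{j-1}$ have been chosen.
Let $B_j$ be the finite set of all $\langle w \rangle$, where $w$ involves no symbols other than $\tau_1, \dots, \tau_{j-1}$ and $\wt(w) < 2 \cdot 4^j$.
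Choose $t_j$ so that $\bar t_j$ satisfies Lemma \ref{lem:switch} with $B = B_j$.

Now define sets of words $\cR_j$ by
\[
\cR_0 = E, \qquad \cR_j = \{ w' \, \tau_j \, w'' : w', w'' \in \cR_{j-1} \} .
\]
A word in $\cR_j$ has $2^j$ letters from $E$, and the symbol $\tau_i$ occurs in it $2^{j-i}$ times when $1 \leq i \leq j$.
There are $|E|^{2^j}$ such words, and each has weight
\[
W_j = 2(4^j - 2^j) .
\]
Note that $W_j = 4^j + 2W_{j-1}$ and $W_j < 2 \cdot 4^j$.

\begin{lemma}\label{lem:unique}
Suppose that $w \in \cR_j$, and that $v$ is a word such that $\langle v \rangle = \langle w \rangle$ and $\wt(v) \leq W_j$.
Then $v = w$.
\end{lemma}

\begin{proof}
If $j = 0$, then $v$ and $w$ lie in $E$, which maps injectively into $Q$.

Suppose that $j \geq 1$ and that the lemma holds for $j-1$.
Write $w = w' \tau_j w''$, where $w', w'' \in \cR_{j-1}$; then $\langle w' \rangle, \langle w'' \rangle \in B_j$.
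Since $\wt(v) < 2 \cdot 4^j$, the word $v$ contains no $\tau_i$ with $i > j$, and contains $\tau_j$ at most once.
If $\tau_j$ did not occur, then $\langle v \rangle$ would lie in $B_j$, contrary to Lemma \ref{lem:switch}(a).
So $v = v' \tau_j v''$, where $\langle v' \rangle, \langle v'' \rangle \in B_j$.
By Lemma \ref{lem:switch}(b), $\langle v' \rangle = \langle w' \rangle$ and $\langle v'' \rangle = \langle w'' \rangle$.

Now $\wt(v') + \wt(v'') \leq 2W_{j-1}$, so one of these two words, say $v'$, has weight at most $W_{j-1}$.
By the inductive hypothesis, $v' = w'$, and so its weight is exactly $W_{j-1}$.
Hence $\wt(v'') \leq W_{j-1}$, and $v'' = w''$ too.
\end{proof}

\begin{proposition}\label{prop:ICC}
If $G$ has an ICC quotient and $1 \leq q < 2$, then there exists $f \in \ell^1(G)$ such that $r_q(f) > 2\norm{\lambda(f)}$.
\end{proposition}

\begin{proof}
Choose $n$ so large that $2^{n/q}/4 > 2 \cdot 2^{(n+1)/2}$, and take $E$, $u$ and $t_1, t_2, \dots$ as above.
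For $z \in \T$, define
\[
f_z = \sum_{i=1}^\infty 2^{-i} z^{4^i} \, u * \delta_{t_i} .
\]
The map $z \mapsto f_z$ is continuous from $\T$ to $\ell^1(G)$, and
\begin{equation}\label{eq:upper}
\norm{\lambda(f_z)} \leq \norm{\lambda(u)} \leq 2^{(n+1)/2}.
\end{equation}

Take $j \geq 1$ and let $k = 2^j - 1$.
Expanding the product, we find that
\[
f_z^k * u = \sum_v z^{\wt(v)} \, c(v) \, \delta_{[v]} ,
\]
where $v$ runs over the words $a_0 \tau_{i_1} \cdots \tau_{i_k} a_k$ with exactly $k$ symbols, and
\[
c(v) = 2^{-(i_1 + \dots + i_k)} \, u(a_0) \cdots u(a_k) .
\]
The series converges absolutely in $\ell^1(G)$.
Hence the function
\[
F_j = \int_{\T} z^{-W_j} f_z^k * u \wrt z
\]
is the sum of $c(v)\delta_{[v]}$ over those of these words that have weight $W_j$.

The words in $\cR_j$ are among them.
By Lemma \ref{lem:unique}, if $w \in \cR_j$, then no other word $v$ in the sum satisfies $[v] = [w]$.
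So the $2^{n2^j}$ points $[w]$, where $w \in \cR_j$, are distinct, and
\[
|F_j([w])| = |c(w)| = \prod_{i=1}^j 2^{-i2^{j-i}} \geq 4^{-2^j} ,
\]
because $\sum_{i \geq 1} i2^{-i} = 2$.
It follows that
\[
\bigl( 2^{n/q}/4 \bigr)^{2^j} \leq \norm{F_j}_q \leq \norm{u}_q \, \sup_{z \in \T} \norm{\lambda_q(f_z)^{2^j-1}} .
\]
We take roots, let $j \to \infty$, and apply Lemma \ref{lem:Dini}, to conclude that $\sup_z r_q(f_z) \geq 2^{n/q}/4$.
By \eqref{eq:upper} and the choice of $n$, some $f_z$ has the required property.
\end{proof}

\subsection*{Proof of Theorem A}

Here is the statement again.

\begin{theoremA}
For a group $G$, the following are equivalent:
\begin{enumerate}[\upshape(a)]
\item $G$ is hermitian;
\item for some $p \in [1,\infty] \setminus \{2\}$, the set $\sigma_p(h)$ is real for all self-adjoint $h \in \ell^1(G)$;
\item every $f \in \ell^1(G)$ that is invertible on $\ell^2(G)$ is invertible in $\ell^1(G)$;
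\item $G$ is rigidly symmetric;
\item no quotient of $G$ is an ICC group.
\end{enumerate}
If $G$ is finitely generated, then these conditions hold if and only if $G$ is virtually nilpotent.
\end{theoremA}

\begin{proof}
Suppose that (e) holds, and let $A$ be a $C^*$-algebra.
Proposition \ref{prop:positive}, with $N_0 = \{e\}$, shows that $r(f) \leq \norm{\lambda(f)}$ for all $f \in \ell^1(G;A)$.
Lemma \ref{lem:Hul} now gives (d), and with $A = \C$ it also gives (c).

Each of (c) and (d) implies (a), and (a) implies (b).

Suppose that (e) fails and that $1 \leq p < 2$.
Choose $q \in (p,2)$.
By Propositions \ref{prop:ICC} and \ref{prop:test}, there is a self-adjoint $h \in \ell^1(G)$ for which $\sigma_p(h)$ is not real.
By duality, the same is true when $p > 2$, so (b) fails.

The last assertion follows from the theorem of \cite{DM56, Mc56} quoted in Section 2.
\end{proof}

\subsection*{Proof of Theorem B}

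For finitely supported functions, we have only finitely many separators at our disposal.
We use \eqref{eq:Mahler} instead to rule out cancellation.

\begin{proposition}\label{prop:growth}
If $G$ has a finitely generated subgroup of exponential growth and $1 \leq q < 2$, then there exists a finitely supported $f$ such that $r_q(f) > 2\norm{\lambda(f)}$.
\end{proposition}

\begin{proof}
Take a finite set $S_0$ for which $\gamma := \lim_k |S_0^k|^{1/k} > 1$.
Then $|S_0^k| \geq \gamma^k$ for all $k$.
Fix $\beta \in (q/2, 1)$, put $S = S_0^m$, and write $n = |S|$.
If $m$ is large enough, then $\gamma^m \geq n^\beta$ and $n^{\beta/q} > C_0\sqrt{n}$, where $C_0$ is the constant in \eqref{eq:random}.
We fix such an $m$, and then
\begin{equation}\label{eq:growth}
|S^k| \geq n^{\beta k}
\qquad\forall k \geq 1 .
\end{equation}
Next, choose a positive integer $R$ so large that
\begin{equation}\label{eq:choiceR}
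n^{\beta R/q} > 2n \bigl( C_0\sqrt{n} \bigr)^R .
\end{equation}

For a matrix $Z \in \T^{S \times S}$, define
\[
f_Z = \sum_{s_0, \dots, s_R \in S} Z_{s_0s_1} Z_{s_1s_2} \cdots Z_{s_{R-1}s_R} \, \delta_{s_1 s_2 \cdots s_R} .
\]
Let $D$ be the diagonal unitary operator on $\C^S \otimes \ell^2(G)$ with entries $\lambda(s)$, where $s \in S$.
Let $J$ be the map from $\ell^2(G)$ to $\C^S \otimes \ell^2(G)$ that sends $\xi$ to $(\xi, \dots, \xi)$; its norm is $\sqrt n$.
Then $\lambda(f_Z) = J^* \bigl( (Z \otimes 1) D \bigr)^R J$, so
\[
\norm{\lambda(f_Z)} \leq n \norm{Z}^R .
\]
By \eqref{eq:random} and the concavity of the logarithm,
\begin{equation}\label{eq:avg-upper}
\int \log \bigl( 2n\norm{Z}^R \bigr) \wrt Z \leq \log \Bigl( 2n \bigl( C_0\sqrt{n} \bigr)^R \Bigr).
\end{equation}

On the other hand, take $k \geq 1$ and write $L = |S^{Rk}|$.
For each $x \in S^{Rk}$, the value $f_Z^k(x)$ is a nonempty sum of monomials in the entries of $Z$, each with coefficient $1$.
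It is therefore a nonzero polynomial with integer coefficients.
By the inequality between arithmetic and geometric means,
\[
\log \norm{f_Z^k}_q \geq \frac{1}{q} \log L + \frac{1}{L} \sum_{x \in S^{Rk}} \log |f_Z^k(x)| .
\]
We integrate, and use \eqref{eq:Mahler} and \eqref{eq:growth}, to obtain
\[
\int \frac{1}{k} \log \norm{\lambda_q(f_Z)^k} \wrt Z \geq \frac{\beta R}{q} \log n .
\]
As $k$ runs through the powers of $2$, the integrands are uniformly bounded above and decrease to $\log r_q(f_Z)$.
By monotone convergence,
\begin{equation}\label{eq:avg-lower}
\int \log r_q(f_Z) \wrt Z \geq \frac{\beta R}{q} \log n .
\end{equation}
Together, \eqref{eq:choiceR}, \eqref{eq:avg-upper} and \eqref{eq:avg-lower} show that for some $Z$,
\[
r_q(f_Z) > 2n\norm{Z}^R \geq 2\norm{\lambda(f_Z)} . \qedhere
\]
\end{proof}

We can now prove the second theorem.

\begin{theoremB}
For a group $G$, the following are equivalent:
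\begin{enumerate}[\upshape(a)]
\item $G$ is quasi-hermitian;
\item for some $p \in [1,\infty] \setminus \{2\}$, the set $\sigma_p(h)$ is real for all finitely supported self-adjoint $h$;
\item every finitely supported $f$ that is invertible on $\ell^2(G)$ is invertible in $\ell^1(G)$;
\item every finitely generated subgroup of $G$ has subexponential growth.
\end{enumerate}
\end{theoremB}

\begin{proof}
Suppose that (d) holds and that $f$ has finite support $S$.
Then
\[
\norm{f^k}_1 \leq |S^k|^{1/2} \norm{f^k}_2 \leq |S^k|^{1/2} \norm{\lambda(f)}^k ,
\]
so $r(f) \leq \norm{\lambda(f)}$.
Lemma \ref{lem:Hul}, applied to the subalgebra of finitely supported functions, gives (c).
Clearly (c) implies (a), and (a) implies (b).

Suppose that (d) fails and that $1 \leq p < 2$.
Choose $q \in (p,2)$, and take $f$ as in Proposition \ref{prop:growth}.
The self-adjoint element supplied by Proposition \ref{prop:test} is finitely supported, and its spectrum on $\ell^p(G)$ is not real.
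Duality deals with the case in which $p > 2$, so (b) fails.
\end{proof}

\section{Applications}

We give some consequences of the two theorems, and one extension.

\subsection*{Locally compact groups with an invariant neighbourhood}

A locally compact group $G$ is called hermitian if $L^1(G)$ is hermitian.
An $L^2$ estimate of the type used in \cite{CHH88, Co23} carries Theorem A over to the following class, which contains all compact, abelian and discrete groups.

\begin{theorem}\label{thm:IN}
Let $G$ be a locally compact group with a compact conjugation-invariant neighbourhood $V$ of the identity.
Then $G$ is hermitian if and only if there is no open normal subgroup $N$ for which $G/N$ is an ICC group.
\end{theorem}

\begin{proof}
If $N$ is open and normal, then integration over its cosets is a star-homomorphism from $L^1(G)$ onto $\ell^1(G/N)$.
So if $G$ is hermitian, then $G/N$ is hermitian, and by Theorem A it is not an ICC group.

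For the converse, note that $G$ is unimodular, and that we may suppose that $V = V^{-1}$.
Let $N_0$ be the open normal subgroup $\bigcup_k V^k$.
It is compactly generated and its conjugacy classes are relatively compact.
Such a group has a relatively compact commutator subgroup \cite{GM71}, so the Haar measure $|V^k|$ grows polynomially in $k$.

We claim that $r(f) \leq \norm{f}_{(N_0)}$ for all $f \in L^1(G)$.
Write $f = g + h$, where $g$ is continuous with compact support and $\norm{h}_1 < \epsilon$.
Split $g$ into the finitely many nonzero functions $g_c$, where $c \in G/N_0$.
Split $h$ into countably many functions that are carried by disjoint measurable sets, each contained in a translate of $V$.
There exists $R$ such that each of the resulting pieces $b$ vanishes off a translate of $V^R$.
Put $m(b) = \norm{\lambda(b)}$ if $b$ is a piece of $g$, and $m(b) = \norm{b}_1$ if $b$ is a piece of $h$.
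Then $\sum_b m(b) \leq \norm{f}_{(N_0)} + 2\epsilon$.
Choose $C \geq 1$ such that $\norm{g_c}_2 \leq C\norm{\lambda(g_c)}$ for all $c$.

Consider a product $F = b_1 * \dots * b_k$ of pieces.
If all the factors come from $h$, then $\norm{F}_1 \leq \prod_i m(b_i)$.
Otherwise, some factor is one of the $g_c$.
Left and right convolution by a given function have the same norm on $L^2(G)$, so $\norm{F}_2 \leq C \prod_i m(b_i)$.
Moreover, $F$ vanishes off a translate of $V^{Rk}$, so $\norm{F}_1 \leq |V^{Rk}|^{1/2}\norm{F}_2$.
Summing over all products, we see that
\[
\norm{f^k}_1 \leq C \bigl( 1 + |V^{Rk}|^{1/2} \bigr) \bigl( \norm{f}_{(N_0)} + 2\epsilon \bigr)^k ,
\]
and the claim follows on taking roots and letting $\epsilon \to 0$.

By hypothesis, $G/N_0$ has no ICC quotient.
The claim, applied to the powers of $f$, and Proposition \ref{prop:positive} show that $r(f) \leq \rho_{N_0}(f) \leq \norm{\lambda(f)}$.
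Lemma \ref{lem:Hul} completes the proof.
\end{proof}

\subsection*{Convolution-dominated matrices}

Let $\mathsf{CD}(G)$ be the Banach star-algebra of operators $M$ on $\ell^2(G)$ whose matrices satisfy
\[
\sum_{x \in G} \sup_{y \in G} |M(xy,y)| < \infty ,
\]
normed by this sum.
Fendler, Gr\"ochenig and Leinert \cite{FGL08} showed that it is inverse-closed in the algebra $\mathcal{B}(\ell^2(G))$ of bounded operators when $G$ is amenable and rigidly symmetric.
We can now say exactly when this happens.

\begin{corollary}
The algebra $\mathsf{CD}(G)$ is inverse-closed in $\mathcal{B}(\ell^2(G))$ if and only if $G$ has no ICC quotient.
\end{corollary}

\begin{proof}
For $M \in \mathsf{CD}(G)$, let $f_M(x)$ be the operator obtained from $M$ by keeping the entries in the positions $(xy,y)$ and replacing the others by $0$.
Then $M \mapsto f_M$ is an isometric star-homomorphism into $\ell^1(G;\mathcal{B}(\ell^2(G)))$.
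The unitary map $\delta_y \otimes \delta_{y'} \mapsto \delta_y \otimes \delta_{yy'}$ intertwines $M \otimes 1$ with $\lambda(f_M)$.
So if $G$ has no ICC quotient, then by Proposition \ref{prop:positive}, the spectral radius of $M$ in $\mathsf{CD}(G)$ is at most its operator norm, and Lemma \ref{lem:Hul}(b) applies.

Conversely, the elements of $\mathsf{CD}(G)$ that commute with right translations are the operators $\lambda(f)$, where $f \in \ell^1(G)$.
So if $\mathsf{CD}(G)$ is inverse-closed, then condition (c) of Theorem A holds.
\end{proof}

\subsection*{Pseudofunction algebras}

For $1 < p < 2$, let $\mathsf{PF}_p^*(G)$ be the completion of $\ell^1(G)$ in the norm $\max\{ \norm{\lambda_p(f)}, \norm{\lambda_{p'}(f)} \}$.
Samei and Wiersma \cite{SW20} showed that this star-algebra contains a finitely supported self-adjoint element with nonreal spectrum when $G$ is nonamenable and has the rapid decay property.
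Both hypotheses may be replaced by a much weaker one.

\begin{corollary}
Suppose that $1 < p < 2$.
The algebra $\mathsf{PF}_p^*(G)$ contains a finitely supported self-adjoint element with nonreal spectrum if and only if $G$ has a finitely generated subgroup of exponential growth.
In particular, this is so for every nonamenable group.
\end{corollary}

\begin{proof}
The spectrum of $h$ in $\mathsf{PF}_p^*(G)$ contains $\sigma_p(h)$ and is contained in $\sigma_1(h)$, so Theorem B applies.
Groups all of whose finitely generated subgroups have subexponential growth are amenable.
\end{proof}

\subsection*{Permanence properties}

Since growth is a quasi-isometry invariant, the two theorems show that, for finitely generated groups, being hermitian and being quasi-hermitian are both quasi-isometry invariants.
The groups that have the second property but not the first are exactly those of intermediate growth.

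\begin{corollary}
The restricted direct product of any family of hermitian groups is hermitian.
\end{corollary}

\begin{proof}
Let $Q$ be a nontrivial quotient of the product.
Some factor has a nontrivial image in $Q$, and by Theorem A, this image has a finite conjugacy class other than $\{e\}$.
The images of the other factors centralise this class, so $Q$ is not an ICC group.
\end{proof}

\subsection*{Random walks}

By \cite{FHTV19}, a countable group has no ICC quotient if and only if it is a Choquet--Deny group, meaning that no nondegenerate probability measure on it has nonconstant bounded harmonic functions.
Hence a countable group satisfies Wiener's lemma if and only if it is a Choquet--Deny group.

\section{Afterthoughts}

Theorems A and B have different answers because the spectral radius is not continuous.
Suppose that $G$ has intermediate growth, and take $f$ as in the proof of Proposition \ref{prop:ICC}, with $q = 1$.
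Every partial sum of the series for $f$ has spectral radius at most $2^{(n+1)/2}$, by \eqref{eq:upper} and the proof of Theorem B, while the full sum has a much larger one.
The pattern $1, 2, 1, 3, 1, 2, 1, \dots$ of the symbols in $\cR_j$ is the one in Kakutani's example of a limit of nilpotent weighted shifts that is not quasinilpotent; see \cite{Ri60}.
It works here for the same reason: the $i$th symbol occurs with frequency $2^{-i}$, so its small coefficient costs little on average.
The locally finite example in \cite{FRW76} is an earlier instance of such a discontinuity in a group algebra.

Neither theorem extends as it stands to all locally compact groups.
The affine group of the real line has exponential growth but is hermitian (see \cite{LP79}), while Samei and Wiersma's theorem shows that $\mathrm{SL}(2,\R)$ is not hermitian, although it has no nontrivial discrete quotient.
The necessary condition in Theorem \ref{thm:IN} holds for every locally compact group, with the same proof, but we have no general characterisation to offer.

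Finally, our constructions leave two matters undecided.
We have no useful control of the word lengths of the elements $t_j$, so we do not know for which groups of intermediate growth the algebras $\ell^1(G)$ with polynomial weights are hermitian.
Also, the function in Proposition \ref{prop:growth} is found by averaging and has complex coefficients.
We do not know whether every group of exponential growth carries a finitely supported integer-valued function that is invertible on $\ell^2(G)$ but not in $\ell^1(G)$.

\end{document}
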